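\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\G}{\mathcal G}
\newcommand{\tG}{\widetilde{\mathcal G}}
\newcommand{\tA}{\widetilde A}
\newcommand{\s}{\boldsymbol s}
\newcommand{\bt}{\boldsymbol t}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\C}{\mathcal C}
\newcommand{\Z}{\mathcal Z}
\newcommand{\R}{\mathbb R}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hdef}{H^2_{\mathrm{def}}}
\newcommand{\tto}{\rightrightarrows}
\DeclareMathOperator{\Hor}{Hor}
\DeclareMathOperator{\Ad}{Ad}

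\title[Local moduli of compact Lie algebroids]{Multiplicative connections and the local moduli of compact Lie algebroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all Lie algebroid structures near the Lie algebroid $A$ of a compact Lie groupoid with $1$-connected source-fibres. Up to isomorphism, each of them arises by adding to the bracket of $A$ a central term, which depends linearly on a class in the deformation cohomology $\Hdef(A)$. Hence deformations are unobstructed, they change neither the orbit foliation nor the isotropy Lie algebras, and $A$ is either rigid or a limit of non-integrable Lie algebroids. A compact family through $A$ locally admits an infinitesimal multiplicative Ehresmann connection exactly when its nearby members are integrable. The proofs use a multiplicative connection on a universal torus extension and a stability theorem for Lie algebroid morphisms. The latter is obtained by Hodge theory along the source-fibres, without the Nash--Moser method.
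\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Ehresmann's theorem says that compact manifolds do not change in smooth families, and its proof consists in transporting the fibres along a connection. Compact Lie groupoids are rigid in the same sense \cite{CMS20,dHF19}. The appropriate connections are the multiplicative ones. They were introduced for extensions in \cite{LSX09}, shown to exist on proper extensions in \cite{FM23}, and defined for arbitrary fibrations by Lau and M\u{a}rcu\c{t} \cite{LM26}, who constructed them on every proper family of Lie groupoids. The infinitesimal notion is also defined in \cite[\S3.2]{LM26}, but it is not studied there.

At the infinitesimal level Ehresmann's theorem fails: the Lie algebroid of a compact Lie groupoid can be deformed into non-integrable ones \cite{AM85}. Crainic and Moerdijk \cite{CM08} introduced the cohomology $H^\bullet_{\mathrm{def}}(A)$ that governs such deformations, and proposed that compactness should imply rigidity when the source-fibres are $2$-connected. Results of this type have been proved with the Nash--Moser method, starting with Conn's theorem \cite{Con85}; see \cite{MZ04}, \cite{Mar14a} and \cite{Wan17}. They describe situations in which nothing moves. When deformations do exist, complete descriptions are rare, a notable one being that of the Poisson structures near a Lie--Poisson sphere \cite{Mar14b}.

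The purpose of this paper is to give such a description for every Lie algebroid $A\to M$ of \emph{strong compact type}, by which we mean the Lie algebroid of a compact Lie groupoid $\G\tto M$ with $1$-connected source-fibres. Nothing is assumed about the second homology of the source-fibres, and the orbits may have varying dimension.

In Section \ref{sec:ext} we construct an extension of $\G$ by a bundle of tori. Its Lie algebroid is an extension
\[
0\to\h\to\tA\to A\to0,\qquad \h_x=H_2(\s^{-1}(x),\R).
\]
A multiplicative Ehresmann connection splits this sequence, with curvature $c\in\Omega^2(A,\h)$. Let $\Z(A)$ be the vector space of equivariant bundle maps $u\colon\h\to A$ with values in the kernel of the anchor. For each $u\in\Z(A)$, the anchor of $A$ and the bracket
\[
[\alpha,\beta]_u=[\alpha,\beta]+u(c(\alpha,\beta))
\]
define a Lie algebroid $A_u$, which is a quotient of $\tA$. Our main result, proved in Section \ref{sec:moduli}, says that there are no other small deformations.

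\begin{theorem}\label{thm:A}
Let $A$ be a Lie algebroid of strong compact type.
\begin{enumerate}
\item Every Lie algebroid structure sufficiently $C^2$-close to that of $A$ is isomorphic to some $A_u$ (Theorem \ref{thm:nearby}).
\item The derivative of $u\mapsto A_u$ is an isomorphism $\Z(A)\cong\Hdef(A)$ (Proposition \ref{prp:Hdef}).
\item $A_u$ and $A_{u'}$ are isomorphic if and only if an automorphism of $\tA$ carries the kernel of $\tA\to A_u$ to that of $\tA\to A_{u'}$ (Proposition \ref{prp:iso}).
\end{enumerate}
\end{theorem}

Thus the deformation problem is linear, although $\Hdef(A)$ may be infinite dimensional. The orbit foliation and the isotropy Lie algebras are always stable. Moreover, $A$ is rigid if and only if $\Hdef(A)=0$, if and only if all nearby structures are integrable (Corollary \ref{cor:rigid}). In particular, $A$ is rigid whenever its generic isotropy Lie algebra has trivial centre, whatever the second homology of the source-fibres.

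Section \ref{sec:fam} contains the infinitesimal counterpart of the theorem of Lau and M\u{a}rcu\c{t} on proper families.

\begin{theorem}\label{thm:B}
Let $\{A_n\}_{n\in N}$ be a compact family of Lie algebroids such that $A=A_{n_0}$ is of strong compact type. Near $n_0$, the family is a quotient of the trivial family with fibre $\tA$. Moreover, the following are equivalent near $n_0$:
\begin{enumerate}
\item the family admits an infinitesimal multiplicative Ehresmann connection;
\item the family is trivial;
\item every member of the family is integrable.
\end{enumerate}
\end{theorem}

The same section gives a normal form around compact orbits, without the assumption on second cohomology that linearization requires (Theorem \ref{thm:normal}).

The analysis is concentrated in Section \ref{sec:stab}, where we prove the following result in a more precise form (Theorem \ref{thm:stab}).

\begin{theorem}\label{thm:C}
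Let $A$ be of strong compact type, and assume that the source-fibres of its groupoid satisfy $H^2(\s^{-1}(x),\R)=0$. Let $\phi\colon A\to B$ be a morphism to an arbitrary Lie algebroid. For every Lie algebroid structure $B'$ sufficiently $C^2$-close to $B$, there is a morphism $A\to B'$ close to $\phi$.
\end{theorem}

For Lie algebras this goes back to \cite{NR67}. Taking $\phi=\id$ gives the rigidity expected in \cite{CM08}, and applying the theorem to $\tA\to A$ leads to Theorem \ref{thm:A}. No derivatives are lost in the proof, because the equation for a morphism only involves derivatives along $A$. We solve it on each source-fibre by Kuranishi's method \cite{Kur65}, and the solutions fit together because they are unique.

Elliptic theory along a single compact leaf was used by Crainic and Fernandes to prove its stability \cite{CF10}. The idea of reading off deformations from a larger rigid object appears in \cite{Mar14b}. The torus extension is a universal version of the prequantization of groupoids \cite{WX91,Cra04}.

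Appendix \ref{app} contains the application of the implicit function theorem.

\section{Preliminaries}

\subsection{Assumptions and conventions}
Lie groupoids are Hausdorff, with one exception: a Lie algebroid is called integrable if it comes from a possibly non-Hausdorff Lie groupoid. We write $\s,\bt$ for the source and target of $\G\tto M$, and $P_x=\s^{-1}(x)$. For an arrow $g\colon x\to y$, right translation is $R_g\colon P_y\to P_x$. We call $\G$ \emph{source-proper} if $\s$ is proper. In this case $\G$ is proper and $\s$ is a fibre bundle.

The Lie algebroid $A=\ker T\s|_M$ has anchor $\rho$ and isotropy Lie algebras $\g_x=\ker\rho_x$. Right translation to the units defines the Maurer--Cartan forms
\[
\theta_x\colon TP_x\to A,\qquad \theta_x\circ TR_g=\theta_y .
\]
They are Lie algebroid morphisms covering $\bt$, and fibrewise isomorphisms. We will often use the following observation. Let $E\to M$ be a vector bundle, and let $\sigma_x$ be a section of $\bt^*E$ over $P_x$ for each $x$. Then
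\begin{equation}\label{eq:descent}
R_g^*\sigma_x=\sigma_y\ \text{ for all }g\colon x\to y
\quad\Longrightarrow\quad
\sigma_x=\bt^*\sigma,\ \text{ where }\sigma(y)=\sigma_y(1_y).
\end{equation}

A Lie algebroid structure on a vector bundle $B\to Y$ is the same as a derivation $d_B$ of degree one of $\Omega(B)=\Gamma(\wedge B^*)$ with $d_B^2=0$. Locally, $\Omega(B)$ has generators $(z^\mu)=(y^i,e^a)$, given by coordinates on $Y$ and a frame of $B^*$. We write $d_Bz^\mu=Q^\mu$, we denote left derivatives by $\partial_\nu$, and we sum over repeated indices. The $C^k$-topology on structures is that of $C^k$-convergence of the coefficients of the $Q^\mu$ on compact sets.

\subsection{Families and connections}
A \emph{multiplicative Ehresmann connection (MEC)} for a surjective submersion of Lie groupoids $\pi\colon\G\to\mathcal H$ is a subbundle $\Hor\subset T\G$ which is complementary to $\ker T\pi$ and is a subgroupoid \cite{LM26}. If $\pi$ covers the identity, it is called an \emph{extension}.

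\begin{theorem}[{\cite[Theorem 4.2]{FM23}}]\label{thm:FM}
If $\G$ is proper, then every extension $\G\to\mathcal H$ admits a MEC.
\end{theorem}

A \emph{family of Lie algebroids} is a Lie algebroid $\mathcal A\to\mathcal M$ with a surjective submersion $\pi_0\colon\mathcal M\to N$ such that $T\pi_0\circ\rho=0$. Its members are the restrictions $A_n$ to the fibres of $\pi_0$. The family is \emph{compact} if $\pi_0$ is proper. An \emph{infinitesimal multiplicative Ehresmann connection (IMEC)} is a connection for $\mathcal A\to N$ whose horizontal bundle is a $\mathcal{VB}$-subalgebroid of $T\mathcal A$ \cite[\S3.2]{LM26}. Equivalently, all horizontal lifts of vector fields on $N$ are linear vector fields whose flows are Lie algebroid automorphisms.

\subsection{The deformation complex of a morphism}
Let $A\to M$ and $B\to Y$ be Lie algebroids, and let $\phi\colon A\to B$ be a vector bundle map covering $f$. Denote by $\C^k(\phi)$ the space of derivations $\Theta\colon\Omega(B)\to\Omega(A)$ of degree $k-1$ along $\phi^*$, so that
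\[
\Theta(a\wedge b)=\Theta(a)\wedge\phi^*b+(-1)^{(k-1)|a|}\phi^*a\wedge\Theta(b).
\]
Locally, $\Theta$ is determined by its components $\Theta^\mu=\Theta(z^\mu)$, which are arbitrary forms of the appropriate degrees. So $\C^k(\phi)$ is the space of sections of a vector bundle $E^k(\phi)\to M$. A connection $\nabla^B$ on $B$ gives an isomorphism
\begin{equation}\label{eq:split}
E^k(\phi)\cong(\wedge^kA^*\otimes f^*B)\oplus(\wedge^{k-1}A^*\otimes f^*TY),\qquad \Theta\mapsto(\Theta_1,\Theta_0),
\end{equation}
where $\Theta(y^i)=\Theta_0^i$ and $\Theta(e)=\langle e,\Theta_1\rangle+\Theta_0^i\wedge\phi^*(\nabla^B_{\partial_i}e)$ for $e\in\Gamma(B^*)$.

The \emph{curvature} of $\phi$ is
\[
F(\phi)=d_A\circ\phi^*-\phi^*\circ d_B\in\C^2(\phi).
\]
It vanishes exactly when $\phi$ is a morphism.

\begin{lemma}\label{lem:bianchi}
For any vector bundle map $\phi$, the components of $F=F(\phi)$ satisfy
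\begin{equation}\label{eq:bianchi}
d_AF^\mu+F^\nu\wedge\phi^*(\partial_\nu Q^\mu)=0.
\end{equation}
\end{lemma}
\begin{proof}
We have $F^\mu=d_A\phi^*z^\mu-\phi^*Q^\mu$. Therefore
\[
d_AF^\mu=-d_A\phi^*z^\nu\wedge\phi^*(\partial_\nu Q^\mu)=-F^\nu\wedge\phi^*(\partial_\nu Q^\mu)-\phi^*(Q^\nu\partial_\nu Q^\mu).
\]
The last term vanishes, because $Q^\nu\partial_\nu Q^\mu=d_B^2z^\mu=0$.
\end{proof}

If $\phi$ is a morphism, then $\C^\bullet(\phi)$ is a complex with differential $\delta\Theta=d_A\circ\Theta+(-1)^k\Theta\circ d_B$. In components,
\begin{equation}\label{eq:delta}
(\delta\Theta)^\mu=d_A\Theta^\mu+(-1)^k\,\Theta^\nu\wedge\phi^*(\partial_\nu Q^\mu).
\end{equation}
If $\phi_\epsilon$ is a path of bundle maps through $\phi$, then $\xi=\frac{d}{d\epsilon}\big|_0\phi_\epsilon^*$ lies in $\C^1(\phi)$, and $\frac{d}{d\epsilon}\big|_0F(\phi_\epsilon)=\delta\xi$. The cohomology of $\C^\bullet(\id_A)$ is the deformation cohomology $H^\bullet_{\mathrm{def}}(A)$ of \cite{CM08}.

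\section{Stability of morphisms}\label{sec:stab}

In this section, $\G\tto M$ is a source-proper Lie groupoid such that every $P_x$ is $1$-connected and $H^2(P_x,\R)=0$. We fix a morphism $\phi\colon A\to B$, covering $f\colon M\to Y$, from its Lie algebroid to an arbitrary Lie algebroid.

\begin{theorem}\label{thm:stab}
Let $U\subset M$ be open, invariant and relatively compact. For every Lie algebroid structure $d'$ in a $C^2$-neighbourhood of $d_B$, there is a morphism $\phi_{d'}\colon A|_U\to(B,d')$, with the following properties.
\begin{enumerate}
\item As $d'\to d_B$ in $C^2$, the map $\phi_{d'}$ tends to $\phi$ in $C^1$, uniformly over $U$.
\item If $d'$ depends smoothly on a parameter, then so does $\phi_{d'}$.
\item If the restriction of $\phi$ to an orbit in $U$ is a morphism to $(B,d')$, then $\phi_{d'}=\phi$ over this orbit.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:C} is the case $U=M$.

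\subsection{Hodge theory along the source-fibres}
Consider the morphisms $\omega_x=\phi\circ\theta_x\colon TP_x\to B$. We have $E^k(\omega_x)=\bt^*E^k(\phi)$, and pullback is a chain map $\C^\bullet(\phi)\to\C^\bullet(\omega_x)$. Denote the differential of the second complex by $\delta_x$.

Choose metrics on $A$ and on the bundles $E^k(\phi)$, and connections on the latter, and pull them back to $P_x$. They define formal adjoints $\delta_x^*$, Laplacians $\Delta_x=\delta_x\delta_x^*+\delta_x^*\delta_x$, and Sobolev and H\"older norms. We fix a H\"older exponent $0<a<1$. Right translations preserve all of these data.

\begin{lemma}\label{lem:hodge}
The complex $\C^\bullet(\omega_x)$ is elliptic, and its second cohomology vanishes. Consequently, $\Delta_x\colon C^{2,a}\to C^{0,a}$ is invertible on sections of $E^2(\omega_x)$, and
\begin{equation}\label{eq:garding}
\|\Theta\|_{H^1}\le C\big(\|\delta_x\Theta\|_{L^2}+\|\delta_x^*\Theta\|_{L^2}\big),\qquad\Theta\in\C^2(\omega_x),
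\end{equation}
with $C$ locally independent of $x$.
\end{lemma}
\begin{proof}
By \eqref{eq:delta}, the operator $\delta_x$ is locally the de Rham differential plus a term of order zero. So the complex is elliptic.

Put $f_x=f\circ\bt|_{P_x}$. By \eqref{eq:split}, the complex consists of the forms on $P_x$ with values in $f_x^*B\oplus f_x^*TY$, where the summands have degrees $0$ and $1$. The differential satisfies the Leibniz rule over $\Omega(P_x)$. Hence $\delta_x=\partial+D+K$, where the three terms raise the form degree by $0$, $1$ and $2$. Here $\partial\colon f_x^*B\to f_x^*TY$ is the anchor of $B$, up to sign, $D$ is a connection, and $K$ is tensorial. From $\delta_x^2=0$ we obtain
\[
D\partial+\partial D=0,\qquad D^2+\partial K+K\partial=0.
\]
Thus $\partial$ has constant rank, and $D$ induces flat connections on its kernel and cokernel. These flat bundles are trivial, since $P_x$ is $1$-connected.

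Filter the complex by form degree. In total degree two, the second page of the spectral sequence consists of $H^2(P_x,\ker\partial)$ and $H^1(P_x,\operatorname{coker}\partial)$, and both vanish. The remaining statements are standard Hodge theory. The constant is locally uniform because the operators depend smoothly on $x$.
\end{proof}

\begin{corollary}\label{cor:vanish}
We have $H^2(\C^\bullet(\phi))=0$. Moreover, $H^1(A,E)=H^2(A,E)=0$ for every representation $E$ of $A$.
\end{corollary}
\begin{proof}
Let $\Theta\in\C^2(\phi)$ be a cocycle. Then $\delta_x^*\Delta_x^{-1}\bt^*\Theta$ is a primitive of $\bt^*\Theta$ on $P_x$. These primitives depend smoothly on $x$ and are related by right translations. By \eqref{eq:descent}, they come from a primitive of $\Theta$. The same argument applies to the de Rham complex of the flat bundle $\bt^*E\to P_x$, which is trivial. (This second statement is known \cite{Cra03}.)
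\end{proof}

\subsection{Proof of Theorem \ref{thm:stab}}
The proof has four steps.

\emph{Step 1: the equation.} Fix a Riemannian metric on $Y$, and use $\nabla^B$ to write a section of $E^1(\phi)$ as $\xi=(\eta,v)$, as in \eqref{eq:split}. For small $\xi$, define the bundle map
\[
\phi_\xi=\tau_v\circ(\phi+\eta)\colon A\to B,
\]
which covers $\exp_f(v)$. Here $\tau_v$ is parallel transport along the geodesics with initial speed $v$. Then $\frac{d}{d\epsilon}\big|_0\phi_{\epsilon\xi}^*=\xi$.

The same formula defines $\omega_{x,\xi}\colon TP_x\to B$ for small sections $\xi$ of $E^1(\omega_x)$. Parallel transport in $B$ and $TY$, together with \eqref{eq:split}, identifies $E^2(\omega_{x,\xi})$ with $E^2(\omega_x)$. At each point, this identification is a smooth function of the value of $\xi$ at that point. Let
\[
\mathcal F_x(\xi,d')\in\Gamma(E^2(\omega_x))
\]
be the curvature of $\omega_{x,\xi}$ with respect to $d'$, under this identification. Then $\mathcal F_x(0,d_B)=0$, and the derivative in $\xi$ at this point is $\delta_x$.

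We look for $\xi$ of the form $\delta_x^*\beta$, where $\beta$ is a section of $E^2(\omega_x)$ that solves
\begin{equation}\label{eq:main}
\Psi_x(\beta,d'):=\mathcal F_x(\delta_x^*\beta,d')+\delta_x^*\delta_x\beta=0.
\end{equation}

\emph{Step 2: the solution.} The derivative of $\Psi_x$ in $\beta$ at $(0,d_B)$ is $\Delta_x$, which is invertible. By Lemma \ref{lem:ift}, there is $r>0$ with the following property. For $x\in\overline U$ and $d'$ close to $d_B$, equation \eqref{eq:main} has exactly one solution $\beta_x$ with $\|\beta_x\|_{C^{2,a}}\le r$. It depends smoothly on $x\in U$ and on parameters. As $d'\to d_B$, both $\beta_x$ and its first derivative in $x$ tend to zero uniformly. Put $\xi_x=\delta_x^*\beta_x$.

\emph{Step 3: invariance.} Right translations preserve equation \eqref{eq:main} and the norms. By uniqueness, $R_g^*\beta_x=\beta_y$ for every $g\colon x\to y$. By \eqref{eq:descent}, we have $\beta_x=\bt^*\beta$ and $\xi_x=\bt^*\xi$, where
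\[
\beta(y)=\beta_y(1_y),\qquad\xi(y)=(\delta_y^*\beta_y)(1_y).
\]
By Step 2, these sections are smooth on $U$, and $\xi\to0$ in $C^1$ as $d'\to d_B$. In particular, each $\beta_x$ with $x\in U$ is smooth.

Set $\phi_{d'}=\phi_\xi$. Properties (1) and (2) follow from Step 2. In the situation of (3), $\omega_x$ is a morphism to $(B,d')$ for all $x$ in the orbit. So $\beta_x=0$ solves \eqref{eq:main}, and (3) follows from uniqueness.

\emph{Step 4: the curvature vanishes.} Let $x\in U$ and $\Theta=\mathcal F_x(\xi_x,d')$. By \eqref{eq:main}, we have $\Theta=-\delta_x^*\delta_x\beta_x$, and therefore $\delta_x^*\Theta=0$.

To estimate $\delta_x\Theta$, cover the compact set $\s^{-1}(\overline U)$ by finitely many open sets, each of which is mapped by $f\circ\bt$ into a compact part of a trivializing chart of $B$. On such a set, the curvature of $\omega_{x,\xi_x}$ has components $(\mathsf N\Theta)^\mu$. Here $\mathsf N$ is a linear map which depends smoothly on the point and on the value of $\xi_x$, and which is the identity when this value is zero. Lemma \ref{lem:bianchi} for $d'$, and formula \eqref{eq:delta}, give
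\begin{align*}
0&=d(\mathsf N\Theta)^\mu+(\mathsf N\Theta)^\nu\wedge\omega_{x,\xi_x}^*(\partial_\nu Q'^\mu),\\
(\delta_x\Theta)^\mu&=d\Theta^\mu+\Theta^\nu\wedge\omega_x^*(\partial_\nu Q^\mu).
\end{align*}
Subtracting, we obtain the pointwise bound
\[
|\delta_x\Theta|\le C\big(\|\xi_x\|_{C^1}+\|d'-d_B\|_{C^1}\big)\big(|\Theta|+|\nabla\Theta|\big),
\]
with $C$ independent of $x$. If $d'$ is close enough to $d_B$, then \eqref{eq:garding} yields $\|\Theta\|_{H^1}\le\frac12\|\Theta\|_{H^1}$ for all $x\in U$. So $\Theta=0$.

Thus every $\phi_{d'}\circ\theta_x=\omega_{x,\xi_x}$ is a morphism to $(B,d')$. Its curvature is the pullback by $\theta_x$ of that of $\phi_{d'}$. Evaluating at the units, we conclude that $\phi_{d'}$ is a morphism. \qed

\section{The universal torus extension}\label{sec:ext}

From now on, $\G\tto M$ is source-proper with $1$-connected source-fibres. We make no assumption on $H^2(P_x,\R)$.

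\subsection{Construction}
Let $\h_x=H_2(P_x,\R)$, let $\Lambda_x\subset\h_x$ be the image of $H_2(P_x,\mathbb Z)$, and put $\mathcal T_x=\h_x/\Lambda_x$. Since $\s$ is a fibre bundle, these form a vector bundle $\h$ and a bundle of tori $\mathcal T$ over $M$.

\begin{proposition}\label{prp:ext}
There is an extension $\tG\to\G$ with kernel $\mathcal T$ such that $\tG$ is source-proper, and its source-fibres $\widetilde P_x$ are $1$-connected and satisfy $H^2(\widetilde P_x,\R)=0$.
\end{proposition}
\begin{proof}
A metric on $A$ gives right-invariant metrics on the source-fibres. Let $\kappa_x\in\Omega^2(P_x,\h_x)$ be the harmonic form such that $\int_\Sigma\kappa_x=[\Sigma]$ for all $2$-cycles $\Sigma$. It depends smoothly on $x$, because the dimension of the space of harmonic forms is locally constant. By uniqueness,
\begin{equation}\label{eq:kappa}
R_g^*\kappa_x=(R_g)_*\circ\kappa_y\qquad\text{for }g\colon x\to y.
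\end{equation}

Consider triples $(g,\gamma,\lambda)$, where $g\in P_x$, $\gamma$ is a smooth integral $1$-chain in $P_x$ with $\partial\gamma=g-1_x$, and $\lambda\in\mathcal T_x$. Let $\tG$ be the set of these triples modulo the relations
\[
(g,\gamma+\partial\Sigma,\lambda)\sim\Big(g,\gamma,\lambda+\int_\Sigma\kappa_x\Big),\qquad\Sigma\text{ a smooth integral $2$-chain in }P_x.
\]
Since $H_1(P_x,\mathbb Z)=0$ and the periods of $\kappa_x$ lie in $\Lambda_x$, the torus $\mathcal T_x$ acts freely and transitively on the fibre over $g$. Define
\[
(g',\gamma',\lambda')\cdot(g,\gamma,\lambda)=\big(g'g,\ (R_g)_*\gamma'+\gamma,\ (R_g)_*\lambda'+\lambda\big).
\]
This product is well defined by \eqref{eq:kappa}. It makes $\tG$ a groupoid with units $(1_x,0,0)$, and the kernel of $\tG\to\G$ is $\mathcal T$.

A smooth family of paths $\gamma(g)$, for $g$ in a small open subset of $\G$, trivializes $\tG$ over this subset. Locally, the difference of two smooth families of $1$-chains with the same boundaries is the boundary of a smooth family of $2$-chains. Hence the transition functions, the product and the inverse are given by integrals of $\kappa$ that depend smoothly on the arrows. So $\tG$ is a Lie groupoid and a torus bundle over $\G$. In particular, it is Hausdorff and source-proper.

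By construction, $\widetilde P_x\to P_x$ is a principal $\mathcal T_x$-bundle with a connection of curvature $\pm\kappa_x$. In its homotopy sequence
\[
0\to\pi_2(\widetilde P_x)\to\pi_2(P_x)\to\Lambda_x\to\pi_1(\widetilde P_x)\to0,
\]
the middle map is, up to sign, the projection $H_2(P_x,\mathbb Z)\to\Lambda_x$. This map is onto and has finite kernel. So $\widetilde P_x$ is $1$-connected and has finite $\pi_2$, and thus $H^2(\widetilde P_x,\R)=0$.
\end{proof}

\subsection{The splitting given by a connection}
Let $q\colon\tA\to A$ be the induced Lie algebroid morphism. Its kernel $\h$ is abelian, so it carries a representation $\nabla$ of $A$. A connected group acts trivially on a torus by automorphisms, and therefore
\begin{equation}\label{eq:central}
\nabla_\alpha\lambda=0\quad\text{at the points where }\rho(\alpha)=0.
\end{equation}
A splitting $\sigma\colon A\to\tA$ of $q$ identifies $\tA$ with $A\oplus\h$. The bracket becomes
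\begin{equation}\label{eq:bracket}
[(\alpha,\lambda),(\beta,\mu)]=\big([\alpha,\beta],\ \nabla_\alpha\mu-\nabla_\beta\lambda+c(\alpha,\beta)\big),
\end{equation}
where $c(\alpha,\beta)=[\sigma\alpha,\sigma\beta]-\sigma[\alpha,\beta]$. The following choice of $\sigma$ makes the deformation problem linear.

\begin{lemma}\label{lem:mec}
There is a splitting $\sigma$ such that $c(\alpha,\zeta)=0$ for all $\alpha,\zeta\in\Gamma(A)$ with $\rho(\zeta)=0$, and such that $c$ vanishes on each $\wedge^2\g_x$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:FM}, the extension $\tG\to\G$ admits a MEC $\Hor$. Since the base map is the identity, $\Hor$ contains $TM$. So $H=\Hor\cap\tA$ is a complement of $\h$ in $\tA$. Let $\sigma$ be the splitting with image $H$.

For $g\colon x\to y$ in $\tG$ and $\zeta\in\tA_x$ with $\rho(\zeta)=0$, we have $\Ad_g\zeta=0_g\cdot\zeta\cdot0_{g^{-1}}$ in $T\tG$. As $\Hor$ is a subgroupoid containing the zero section, $H\cap\ker\rho$ is $\Ad$-invariant. Differentiate this along the local bisections generated by $\sigma\alpha$. It follows that $[\sigma\alpha,\sigma\zeta]$ is a section of $H$ whenever $\rho(\zeta)=0$, which is the first claim. Differentiating along the isotropy group at $x$ gives the second.
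\end{proof}

We fix such a splitting for the rest of the paper.

\subsection{Twists}
\begin{definition}
Let $\Z(A)$ be the vector space of bundle maps $u\colon\h\to A$ over the identity such that
\[
\rho\circ u=0,\qquad[\alpha,u\lambda]=u(\nabla_\alpha\lambda)\quad\text{for all }\alpha\in\Gamma(A),\ \lambda\in\Gamma(\h).
\]
The \emph{twist} $A_u$ is the vector bundle $A$ with the anchor $\rho$ and the bracket $[\alpha,\beta]_u=[\alpha,\beta]+u(c(\alpha,\beta))$.
\end{definition}

By \eqref{eq:central}, every $u\in\Z(A)$ maps $\h_x$ into the centre of $\g_x$. For an arbitrary bundle map $u\colon\h\to A$, put
\[
q_u\colon\tA\to A,\quad q_u(\alpha,\lambda)=\alpha+u\lambda,\qquad\kk_u=\ker q_u=\{(-u\lambda,\lambda)\}.
\]

\begin{lemma}\label{lem:twist}
\begin{enumerate}
\item If $u\in\Z(A)$, then $A_u$ is a Lie algebroid with the same isotropy Lie algebras as $A$, and $q_u\colon\tA\to A_u$ is a morphism. Its kernel $\kk_u$ is central in the isotropy Lie algebras of $\tA$.
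\item Let $u\colon\h\to A$ be a bundle map, and let $A'$ be a Lie algebroid structure on $A$ such that $q_u\colon\tA\to A'$ is a morphism. Then $u\in\Z(A)$ and $A'=A_u$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{eq:central}, \eqref{eq:bracket} and Lemma \ref{lem:mec},
\[
[(\alpha,\mu),(-u\lambda,\lambda)]=(-u\nabla_\alpha\lambda,\nabla_\alpha\lambda).
\]
So the sections of $\kk_u$ form an ideal on which the anchor vanishes, and \eqref{eq:central} shows that $\kk_u$ is central in the isotropy. The quotient Lie algebroid is $A_u$. Its isotropy Lie algebras are those of $A$, by Lemma \ref{lem:mec}.

(2) Compatibility of $q_u$ with the anchors, and with the brackets of the pairs $(\alpha,0),(\beta,0)$ and $(\alpha,0),(0,\lambda)$, reads
\begin{equation}\label{eq:three}
\rho'(\alpha+u\lambda)=\rho(\alpha),\qquad[\alpha,\beta]'=[\alpha,\beta]+uc(\alpha,\beta),\qquad[\alpha,u\lambda]'=u\nabla_\alpha\lambda.
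\end{equation}
The first identity gives $\rho'=\rho$ and $\rho\circ u=0$. Hence $c(\alpha,u\lambda)=0$ by Lemma \ref{lem:mec}. The other two identities then give $[\alpha,u\lambda]=u\nabla_\alpha\lambda$.
\end{proof}

\section{Local moduli}\label{sec:moduli}

\subsection{Nearby structures}
\begin{theorem}\label{thm:nearby}
Let $U\subset M$ be open, invariant and relatively compact, and let $u_0\in\Z(A)$. For every Lie algebroid structure $A'$ on $A$ that is sufficiently $C^2$-close to $A_{u_0}$, there are $u\in\Z(A|_U)$ and a morphism
\[
\Phi\colon(A|_U)_u\to A'
\]
which is a fibrewise isomorphism covering a local diffeomorphism. The pair $(u,\Phi)$ tends to $(u_0,\id)$ in $C^1$ as $A'\to A_{u_0}$, and it depends smoothly on parameters. If $A'$ and $A_{u_0}$ restrict to the same Lie algebroid over an orbit in $U$, then $u=u_0$ and $\Phi=\id$ over this orbit.

If $U=M$ is compact, then $\Phi$ is an isomorphism.
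\end{theorem}
\begin{proof}
By Proposition \ref{prp:ext}, Theorem \ref{thm:stab} applies to $\tG$ and the morphism $q_{u_0}\colon\tA\to A_{u_0}$. It provides a morphism $\phi\colon\tA|_U\to A'$ that is $C^1$-close to $q_{u_0}$.

The bundle map $\Phi=\phi\circ\sigma$ is $C^1$-close to $q_{u_0}\circ\sigma=\id$. So it is a fibrewise isomorphism covering a local diffeomorphism, and it is invertible if $U=M$ is compact. Let $A''$ be the structure on $A|_U$ obtained by pulling back $A'$ along $\Phi$. Since $\phi$ and $\Phi$ have the same base map, there is a unique bundle map $u\colon\h|_U\to A|_U$ with $\phi=\Phi\circ q_u$. Then $q_u$ is a morphism to $A''$. By Lemma \ref{lem:twist}, $u\in\Z(A|_U)$ and $A''=(A|_U)_u$. The remaining claims follow from properties (1)--(3) in Theorem \ref{thm:stab}.
\end{proof}

For $u_0=0$ this proves Theorem \ref{thm:A}(1). Letting $u_0$ vary, we see that for compact $M$ the structures isomorphic to a twist of $A$ form a $C^2$-open set.

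\subsection{Deformation cohomology}
For $u\in\Z(A)$, write $d_{A_u}=d_A+\gamma_u$. The map $u\mapsto\gamma_u$ is linear. Since $A_{\epsilon u}$ is a Lie algebroid for all $\epsilon$, the element $\gamma_u\in\C^2(\id_A)$ is a cocycle.

\begin{proposition}\label{prp:Hdef}
The map $\Z(A)\to\Hdef(A)$, $u\mapsto[\gamma_u]$, is an isomorphism.
\end{proposition}
\begin{proof}
For a bundle map $u\colon\h\to A$, put $\xi_u=\frac{d}{d\epsilon}\big|_0q_{\epsilon u}^*\in\C^1(q)$. These are exactly the elements of $\C^1(q)$ annihilated by $\sigma^*$. For $\gamma\in\C^2(\id_A)$, the equation $\delta\xi_u=q^*\circ\gamma$ says that $q_{\epsilon u}$ is a morphism to $(A,d_A+\epsilon\gamma)$ modulo $\epsilon^2$. By the first order terms of \eqref{eq:three}, and by Lemma \ref{lem:twist}(1), this holds if and only if $u\in\Z(A)$ and $\gamma=\gamma_u$.

Let $\gamma$ be a cocycle. By Corollary \ref{cor:vanish}, applied to $\tG$, we have $q^*\circ\gamma=\delta\xi$ for some $\xi\in\C^1(q)$. Put $D=\sigma^*\circ\xi\in\C^1(\id_A)$. Then $\xi-q^*\circ D=\xi_u$ for some $u$, and $\delta\xi_u=q^*\circ(\gamma-\delta D)$. Hence $\gamma-\delta D=\gamma_u$, which proves surjectivity.

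Suppose next that $\gamma_u=\delta D$. Then $\xi_u-q^*\circ D$ is a cocycle in $\C^1(q)$. Such a cocycle is the same as a morphism, lifting $q$, from $\tA$ to the tangent Lie algebroid $TA\to TM$. It covers a vector field $v$ on $M$. Since $\tG$ has $1$-connected source-fibres, this morphism integrates to a morphism $\tG\to T\G$ that lifts $\tG\to\G$ \cite{MX00}.

The integrated morphism sends $\mathcal T_x$ into the group of vectors at $1_x$ with source and target $v_x$. This is the vector group $v_x+\g_x$. The resulting homomorphism $\mathcal T_x\to\g_x$ has derivative $u_x$, and it is trivial because $\mathcal T_x$ is compact. So $u=0$.
\end{proof}

\subsection{Isomorphisms between twists}
\begin{proposition}\label{prp:iso}
For $u,u'\in\Z(A)$, every isomorphism $\psi\colon A_u\to A_{u'}$ lifts to an automorphism of $\tA$. Hence $A_u\cong A_{u'}$ if and only if an automorphism of $\tA$ maps $\kk_u$ onto $\kk_{u'}$.
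\end{proposition}
\begin{proof}
The abelian ideal $\kk_{u'}$ is a representation of $A_{u'}$. It pulls back along $\psi\circ q_u$ to a representation $E$ of $\tA$. The obstruction to lifting $\psi\circ q_u$ through $q_{u'}$ to a morphism $\widetilde\psi\colon\tA\to\tA$ lies in $H^2(\tA,E)$. This group vanishes by Corollary \ref{cor:vanish}. In the same way, $\psi^{-1}$ has a lift $\widetilde\psi'$.

The composition $\widetilde\psi'\circ\widetilde\psi$ lifts the identity of $A_u$. So it equals $\id+z$, where $z\colon\tA\to\kk_u$ is a $1$-cocycle. Since $H^1(\tA,\kk_u)=0$, we have $z=[\,\cdot\,,k]$ for a section $k$ of $\kk_u$. Then $z$ vanishes on $\kk_u$, so $z^2=0$ and $\id+z$ is invertible. Thus $\widetilde\psi$ is fibrewise injective. As it covers a diffeomorphism, it is an automorphism.
\end{proof}

This completes the proof of Theorem \ref{thm:A}.

\subsection{Rigidity and integrability}
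\begin{lemma}\label{lem:count}
For each $x\in M$, the set $\{u_x\mid u\in\Z(A),\ A_u\text{ is integrable}\}$ is countable.
\end{lemma}
\begin{proof}
If $A_u$ is integrated by $\mathcal H$, then $q_u$ integrates to a morphism $\tG\to\mathcal H$ \cite{MX00}. Its kernel on the compact isotropy group $\widetilde G_x$ is a closed subgroup with Lie algebra $\kk_{u,x}$, which is central by Lemma \ref{lem:twist}. So $\kk_{u,x}$ is the Lie algebra of a closed subtorus in the centre of the identity component of $\widetilde G_x$. There are countably many such subtori, and $\kk_{u,x}$ determines $u_x$.
\end{proof}

Call a Lie algebroid \emph{rigid} if all structures in some $C^2$-neighbourhood are isomorphic to it.

\begin{corollary}\label{cor:rigid}
For a Lie algebroid $A$ of strong compact type, the following are equivalent:
\begin{enumerate}
\item $A$ is rigid;
\item all Lie algebroid structures close to $A$ are integrable;
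\item $\Hdef(A)=0$.
\end{enumerate}
They hold whenever $\g_x$ has trivial centre for $x$ in a dense subset of $M$.
\end{corollary}
\begin{proof}
Clearly (1) implies (2). If $u\in\Z(A)$ is non-zero, then by Lemma \ref{lem:count} the twist $A_{\epsilon u}$ is integrable for only countably many $\epsilon$. So (2) implies $\Z(A)=0$, which is (3) by Proposition \ref{prp:Hdef}. By Theorem \ref{thm:nearby}, (3) implies (1). The last claim holds because the elements of $\Z(A)$ take values in the centres of the $\g_x$.
\end{proof}

\begin{example}\label{ex:AM}
Let $\G$ be the gauge groupoid of the circle bundle $S^3\times S^2\to S^2\times S^2$. Then $\tG$ is the gauge groupoid of the torus bundle $S^3\times S^3\to S^2\times S^2$, and $\Z(A)=\R$. Let $\omega_1,\omega_2$ be the normalized area forms of the two factors of the base. For the product splitting and a suitable orientation of $\h$, the twist $A_u$ is the extension of $T(S^2\times S^2)$ by $\R$ with curvature $\omega_1+u\,\omega_2$. For irrational $u$ this is the standard non-integrable Lie algebroid \cite{AM85}.

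Taking the product of $\G$ with the unit groupoid of a compact manifold $X$ gives an example with $\Z(A)=C^\infty(X)$.
\end{example}

\begin{example}
Let the circle act on $S^2$ by rotations. The groupoid $\G$ of Example \ref{ex:AM} acts on the associated $S^2$-bundle over $S^2\times S^2$. The action groupoid is compact, its source-fibres are $S^3\times S^2$, and its isotropy is trivial on a dense set. By Corollary \ref{cor:rigid}, its Lie algebroid is rigid, although the source-fibres have non-zero second cohomology.
\end{example}

The next example shows that the source-fibres have to be simply connected.

\begin{example}
For compact $M$, the Lie algebroid $M\times\R$ with zero anchor and bracket integrates to the compact groupoid $M\times S^1$. Every small vector field on $M$ is the anchor of a nearby structure. So the orbit foliation is not stable.
\end{example}

\section{Families of Lie algebroids}\label{sec:fam}

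\subsection{Connections and local triviality}
\begin{proof}[Proof of Theorem \ref{thm:B}]
Over a small ball $O$ around $n_0$, trivialize the proper submersion $\pi_0$ and the vector bundle $\mathcal A$. The family becomes a smooth family of structures $A_n$ on the vector bundle $A\to M$. After shrinking $O$, Theorem \ref{thm:nearby} gives isomorphisms $\Phi_n\colon A_{u_n}\to A_n$, depending smoothly on $n$, with $u_{n_0}=0$. The maps $\Phi_n\circ q_{u_n}$ present $\mathcal A|_O$ as a quotient of $O\times\tA$.

(3)$\implies$(2): If all $A_n$ with $n\in O$ are integrable, then for each $x\in M$ the continuous map $n\mapsto(u_n)_x$ has countable image, by Lemma \ref{lem:count}. So it is constant. Thus $u_n=0$, and the maps $\Phi_n$ trivialize the family.

(2)$\implies$(1),(3): The product connection is an IMEC, and $A$ is integrable.

(1)$\implies$(2): An IMEC induces a connection on $\pi_0$, which is complete because $\pi_0$ is proper. The horizontal lifts to $\mathcal A$ are linear, so the IMEC is complete as well. Parallel transport along the rays of $O$ is by Lie algebroid isomorphisms, and it trivializes the family.
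\end{proof}

\subsection{Normal form around an orbit}
Let $L$ be a compact orbit of a Lie algebroid $B$, with normal bundle $\nu$. The restriction $B_L$ acts linearly on $\nu$, and the action Lie algebroid $B_{\mathrm{lin}}=B_L\ltimes\nu$ is the linearization of $B$ along $L$.

Suppose that $B_L$ is of strong compact type, with groupoid $\G_L$. Then $B_{\mathrm{lin}}$ is integrated by $\G_L\ltimes\nu$, which is source-proper and has $1$-connected source-fibres. So the twists of $B_{\mathrm{lin}}$ are defined. Let $U\subset\nu$ be the open unit disc bundle of an invariant metric.

\begin{theorem}\label{thm:normal}
If $B_L$ is of strong compact type, then near $L$ the Lie algebroid $B$ is isomorphic to a twist $(B_{\mathrm{lin}}|_U)_u$, where $u$ vanishes along $L$. The isomorphism is the identity on $B_L$.
\end{theorem}
\begin{proof}
Identify a tubular neighbourhood of $L$ with $\nu$, and the vector bundle $B$ with the pullback of $B_L$. Multiplication by $\epsilon\neq0$ on $\nu$ lifts to a bundle automorphism. Let $B_\epsilon$ be the pullback of the structure of $B$ along it.

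The normal components of the anchor vanish on $L$. Therefore $B_\epsilon$ extends smoothly to $\epsilon=0$, with $B_0=B_{\mathrm{lin}}$, and every $B_\epsilon$ restricts to $B_L$ over $L$. For small $\epsilon\neq0$, Theorem \ref{thm:nearby} gives a morphism $\Phi\colon(B_{\mathrm{lin}}|_U)_u\to B_\epsilon$, with $u=0$ and $\Phi=\id$ over $L$. It is a fibrewise isomorphism, and its base map is a local diffeomorphism fixing $L$. So it is an isomorphism between neighbourhoods of $L$. Finally, $B_\epsilon$ is isomorphic to $B$.
\end{proof}

If the source-fibre of $\G_L$ has vanishing second real cohomology, then $\h=0$ and $B$ is linearizable around $L$. For a fixed point, this is the smooth linearization theorem for Lie algebroids with compact semisimple isotropy \cite{MZ04}.

The proof of Theorem \ref{thm:stab} uses the vanishing of a cohomology group on every source-fibre. When the source-fibres have infinite fundamental group, we do not know whether the vanishing of $\Hdef(A)$ can replace it.

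\begin{question}
Let $A$ be the Lie algebroid of a compact Lie groupoid with connected source-fibres, and assume that $\Hdef(A)=0$. Is $A$ rigid?
\end{question}

\appendix
\section{The implicit function theorem along the source-fibres}\label{app}

We use the notation of Section \ref{sec:stab}. The compact set $\overline U$ is invariant. Cover it by finitely many open balls $O\subset M$ with the following properties. Over a neighbourhood of $\overline O$, the bundle $\s$ is trivial with fibre $P$, the units correspond to a fixed point of $P$, and the bundles $\bt^*E^k(\phi)$ are pulled back from $P$. For $x\in\overline O$, the H\"older spaces on $P_x$ are then identified with fixed Banach spaces, and their norms are uniformly equivalent. Derivatives in $x$ refer to these identifications.

\begin{lemma}\label{lem:ift}
There are $r>0$ and a $C^2$-neighbourhood $\mathcal U$ of $d_B$ such that, for $x\in\overline U$ and $d'\in\mathcal U$, equation \eqref{eq:main} has exactly one solution $\beta_x(d')$ with $\|\beta_x(d')\|_{C^{2,a}}\le r$. The solution is a smooth $C^{2,a}$-valued function of $x\in U$, and of any parameter on which $d'$ depends smoothly. As $d'\to d_B$, both $\beta_x(d')$ and $\partial_x\beta_x(d')$ tend to zero uniformly.
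\end{lemma}
\begin{proof}
Only the restriction of $d'$ to a compact neighbourhood of the image of the balls under $f\circ\bt\circ\s^{-1}$ matters. We let $d'$ vary in the Banach space of derivations of degree one and class $C^2$ over this neighbourhood. The condition $d'^2=0$ is not needed here.

We first check that $(x,\beta,d')\mapsto\Psi_x(\beta,d')\in C^{0,a}$ is of class $C^1$ near $\overline O\times\{0\}\times\{d_B\}$. The operators $\delta_x$ and $\delta_x^*$ depend smoothly on $x$, and $\xi=\delta_x^*\beta$ lies in $C^{1,a}$. In local charts, $\mathcal F_x(\xi,d')$ is the sum of two terms.
\begin{itemize}
\item The first is a smooth function of $x$, the point of $P$ and the $1$-jet of $\xi$. It does not involve $d'$, and it defines a smooth map from $C^{1,a}$ to $C^{0,a}$.
\item The second is built from smooth functions of $\xi$ and from the coefficients of $d'$, composed with the base map of $\omega_{x,\xi}$. Composition $C^2\times C^1\to C^1$ is of class $C^1$, so this term is of class $C^1$.
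\end{itemize}
If $d'$ is smooth and depends smoothly on a parameter, then $\Psi$ is smooth in $x$, $\beta$ and the parameter.

We have $\Psi_x(0,d_B)=0$ and $\partial_\beta\Psi_x(0,d_B)=\Delta_x$. By continuity and compactness, we can choose first $r$ and then $\mathcal U$ so that
\[
\big\|1-\Delta_x^{-1}\partial_\beta\Psi_x(\beta,d')\big\|\le\tfrac12,\qquad\big\|\Delta_x^{-1}\Psi_x(0,d')\big\|\le\tfrac r4
\]
for all $x\in\overline U$, $\|\beta\|\le r$ and $d'\in\mathcal U$. Here the norms are the intrinsic ones on $P_x$. Then $\beta\mapsto\beta-\Delta_x^{-1}\Psi_x(\beta,d')$ is a contraction of the closed ball of radius $r$. Its unique fixed point satisfies
\[
\|\beta_x(d')\|\le2\big\|\Delta_x^{-1}\Psi_x(0,d')\big\|\le\tfrac r2 .
\]
The middle term tends to zero uniformly in $x$ as $d'\to d_B$.

The derivative $\partial_\beta\Psi_x$ is invertible at the solution. So the implicit function theorem gives the smooth dependence, together with the formula
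\[
\partial_x\beta_x=-(\partial_\beta\Psi_x)^{-1}\,\partial_x\Psi_x(\beta_x,d').
\]
The inverse is uniformly bounded, and $\partial_x\Psi$ is continuous and vanishes at $(0,d_B)$ for all $x$. Hence $\partial_x\beta_x(d')\to0$ uniformly.
\end{proof}

\end{document}
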